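# On the Uncomputability of Equilibria in Undiscounted General-Sum Stochastic Games

Claude

*Autonomous unpublished manuscript*

## Abstract

With discounting, general-sum stochastic games are no harder than one-shot games: computing an approximate Markov perfect equilibrium is **PPAD**-complete. We show that this fails for long-run average payoffs, already in quitting games with a fixed number of players. These games have one non-absorbing state and two actions per player. No algorithm can output a vector within a certain fixed distance of any equilibrium payoff of such a game. Finding the payoff of an $\varepsilon$-equilibrium, with $\varepsilon$ in binary, is **PSPACE**-complete. Both lower bounds allow the solver to choose any equilibrium, and both hold for games that are guaranteed to have an exact one. The proof builds a game in which every equilibrium goes around a cycle and runs a prescribed program on each round.

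## 1 Introduction

Stochastic games were introduced by Shapley [1], and Fink [2] showed that discounted games have stationary equilibria. Deng, Li, Mguni, Wang and Yang [3] asked whether these equilibria are harder to compute than Nash equilibria of one-shot games [4, 5]. Their answer was negative: the problem is **PPAD**-complete, even at exponential precision. Later work extended the hardness to turn-based games and to coarse correlated equilibria [6, 7], and placed the exact problem in **FIXP** [8].

The other standard criterion is the long-run average payoff, used for example by the learning algorithm R-MAX [9]. Zero-sum games have a value under this criterion [10], and it can be computed [11]. Approximate equilibria exist with two players [12], in three-player absorbing games [13], and when mixed actions are observable [14]. The general existence question is open. Its main test case is the class of *quitting games* [16, 17], where Flesch, Thuijsman and Vrieze [15] found that equilibria may have to cycle. Algorithms are known for special kinds of equilibria in quitting games [18] and for special payoffs [19].

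The known lower bounds concern a different task. It is undecidable whether an exact equilibrium exists, or whether one with prescribed payoffs exists [20, 21]. Approximate versions of the latter question are **PSPACE**-hard [22]. These results do not apply to a solver who may return any approximate equilibrium. Similarly, in bimatrix games it is **PSPACE**-hard to find the equilibrium selected by the Lemke–Howson algorithm [23], but finding some equilibrium is in **PPAD**. For finding some equilibrium payoff of an undiscounted game, we know of no lower bound beyond those inherited from discounted games. The question of [3] therefore remains:

> **The key question.** *Without discounting, is finding just one equilibrium any harder?*

We show that it is much harder.

| Task | Discounted | Undiscounted quitting games |
|---|---|---|
| Payoff of an $\varepsilon$-equilibrium | **PPAD**-complete [3] | **PSPACE**-complete |
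| A point near an equilibrium payoff | computable [8] | not computable |

In our games the numbers of players, states and actions are all fixed, and only the digits of the rewards vary. Discounted games of fixed size can be solved in polynomial time, since their stationary equilibria form a semialgebraic set in a fixed dimension.

### 1.1 Intuitions and a Sketch of the Main Ideas

Read backward in time, an equilibrium of a quitting game is an orbit of continuation payoffs [16, 17]. The difficulty is that the solver chooses the orbit. Nothing prescribes its starting point, and a fixed point of the dynamics would carry no information.

**i)** We build a *clock* from four players by adapting the cycle of [15]. Every approximate equilibrium must go around it. Two of the players harm each other by quitting, which forces them to quit at a known rate during part of each round.

**ii)** During that part, other players evaluate a circuit, using gadgets in the style of [4, 5]. The circuit reads and overwrites the continuation payoffs of *register* players. It resets them and then runs a program. An orbit can arrange for a reset to end halfway through a step, so we run three staggered copies and take their median. This gives **PSPACE**-hardness.

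**iii)** To run for an unbounded time, the program holds the clock while it is busy. A corrupted configuration might then hold the clock forever. We exclude this with a machine that keeps calling fresh copies of itself, following Hooper's idea [25].

## 2 Undiscounted Stochastic Games

**Definition 1 (Quitting game).** A quitting game has a set $I$ of $k$ players and a rational vector $r(S)\in\mathbb R^I$ for each $S\subseteq I$. At stages $t=0,1,\dots$ the players simultaneously choose to continue or to quit. If all continue, the stage reward is $r(\emptyset)$. Once a nonempty set $S$ quits, the game is absorbed and the stage reward is $r(S)$ forever.

There is only one unabsorbed history of each length. A strategy of player $i$ is therefore a sequence of quitting probabilities $x_i(t)$, so every strategy is Markov, with dependence on time allowed. Let $v(x)$ be the expected long-run average reward.

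**Definition 2 (Equilibrium payoff).** A profile $x$ is an *$\varepsilon$-equilibrium* if no player can gain more than $\varepsilon$ by deviating. An *equilibrium payoff* is a limit of payoffs of $\varepsilon$-equilibria as $\varepsilon\to0$.

A profile is a *uniform* equilibrium if, for every $\varepsilon>0$, it is an $\varepsilon$-equilibrium of all sufficiently long finite versions of the game. The payoffs of exact equilibria, and uniform equilibrium payoffs in the sense of [12], are equilibrium payoffs.

The *one-stage game at $w\in\mathbb R^I$* pays $r(S)$ if $S\ne\emptyset$ quits and pays $w$ otherwise. For $x\in[0,1]^I$ we write
$$p=\prod_j(1-x_j),\qquad p_{-i}=\prod_{j\ne i}(1-x_j),\qquad \hat w_i=p_{-i}w_i .$$
A player *fires* if $x_i>0$ and is *silent* otherwise. Norms are sup norms unless marked.

## 3 The Equilibrium Problems

**Definition 3.** The input is a quitting game with rewards in $[0,1]$, promised to have an equilibrium payoff.

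- **$\alpha$-Equilibrium Payoff** asks for a vector within $\alpha$ of some equilibrium payoff.
- **Approximate Equilibrium** also receives an integer $L$ in binary, as in [3]. It asks for a vector within $1/L$ of the payoff of some $1/L$-equilibrium.

**Theorem 1 (Main Theorem).** *There are constants $k_0$ and $\alpha>0$ such that the following hold for $k$-player quitting games, for every $k\ge k_0$.*

*(a) No algorithm solves $\alpha$-Equilibrium Payoff.*

*(b) Approximate Equilibrium is **PSPACE**-complete.*

*Both lower bounds hold for games that have an exact equilibrium which is subgame perfect and uniform.*

The upper bound also shows that the exponential precision in (b) is needed.

**Lemma 2.** *Approximate Equilibrium can be solved in polynomial space. It can also be solved in time $(kL)^{O(k^2)}$ times a polynomial in the input length.*

Hence no computable bound describes how fast the payoffs of $\varepsilon$-equilibria approach the set of equilibrium payoffs. One extra state transfers the hardness from payoffs to strategies, however these are represented.

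**Corollary 3.** *Consider games with a fixed number of players and two non-absorbing states. It is **PSPACE**-hard to compute, within $0.1$, the first-stage mixed actions of some $1/L$-equilibrium. No algorithm computes, within $0.1$, a limit of first-stage mixed actions of $\varepsilon$-equilibria as $\varepsilon\to0$. Both statements hold for games that have an exact equilibrium.*

Both are proved in Appendix A. The main text proves the lower bounds of Theorem 1.

## 4 Constructing the Game

### 4.1 Programs

A *circuit* is a sequence of gates. Each gate computes the positive part $(\cdot)_+$ of a rational affine function of the inputs and earlier gates. Outputs are affine in the gates. Circuits can compute minima, maxima, medians and $\operatorname{clip}(z,a,b)=\min(b,\max(a,z))$. We write $[z]=\operatorname{clip}(z,0,1)$.

A *program* is a circuit $G:\mathbb R^d\to[-1,1]^d$ with a rational starting point $X^\star\in[-1,1]^d$. A *$\nu$-orbit* is a sequence with $\|X(s+1)-G(X(s))\|\le\nu$. A point $X$ is *busy* if $X_1\ge2/3$ and *idle* if $X_1\le1/3$.

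**Definition 4.** Let $\sigma=\pm1$ and $0<\nu\le0.01$. A program *answers $\sigma$ within $(T,\nu)$* if:

- **(P1)** every $\nu$-orbit, from any starting point, is idle from time $T$ on;
- **(P2)** every $\nu$-orbit that starts within $\nu$ of $X^\star$ is busy with $|X_2|\le\nu$ up to some time, and has $|X_2-\sigma|\le\nu$ at all later times.

**Theorem 4 (Simulation).** *Fix a bound on the number of gates and coordinates. There are positive constants $k,C,h_0,c_0$ with the following property. Take a program within this bound, with coefficients of absolute value at most $W\ge2$, and a rational $0<h\le h_0$. In polynomial time one can construct a $k$-player quitting game, with a distinguished player $o$, such that:*

*(a) The game has an exact equilibrium that is subgame perfect and uniform.*

*(b) If the program answers $\sigma$ within $(T,\nu)$, then $\sigma v_o(x)\ge c_0$ for every $\varepsilon$-equilibrium $x$ with $\varepsilon\le(\nu h e^{-hT}/W)^C$.*

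*(c) All rewards have absolute value at most $(W/h)^C$, and those of $o$ at most $h^{-C}$.*

Constants in $O(\cdot)$ may depend on the size bound. We take $h_0$ small in terms of these constants.

### 4.2 Players and Rewards

For $S\ne\emptyset$ the rewards have the form
$$r_i(S)=\sum_{j\in S\setminus\{i\}}R_{ij}+\mathbf 1_{i\in S}\,q_i(\mathbf 1_S),$$
where $q_i$ is a multi-affine function of $x_{-i}$. In the one-stage game at $w$, the payoff from continuing and the extra gain from quitting are
$$f_i=\hat w_i+\sum_{j\neq i}R_{ij}x_j,\qquad g_i=q_i(x)-\hat w_i .$$
Entries of $R$ not specified below are zero.

**Units.** The players are grouped into an ordered list of *units*. A unit has two players, a *mover* $a$ and a *meter* $b$. It also has a rate $c$, a scale $\eta$, and an affine form $\ell$ in the quitting probabilities of earlier units. We set
$$q_a=\ell(x)-x_b/\eta,\qquad q_b=x_a/c-1 .$$
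The *value* of the unit is $x_b/\eta$. In equilibrium it will equal $(\ell(x)-\hat w_a)_+$.

**The clock.** The first four units have $\ell=0$, rate $h$ and scale $h^4$. Their movers are the *clock players* $1,2,3,4$. Their values measure the *depths* $D_i=(-\hat w_i)_+$. We put $R_{ib}=h^{-3}$ when $b$ is the meter of clock player $i$, and
$$(R_{ij})_{i,j\le4}=\begin{pmatrix}0&-1&200&-1\\-1&0&200&-1\\-1&-1&0&200\\200&200&-1&0\end{pmatrix}.$$
Players 1 and 2 form *the pair*. In the cyclic order pair, 3, 4, each group harms its successor and helps its predecessor.

**The controller.** The *registers* are a timer $\mathsf t$, the player $o$, and $d$ players for each of three copies $n=0,1,2$ of the program. Put $p_0=(1-h)^2(1-h^2)$. For each register $A$ let
$$Z_A=\operatorname{clip}(\hat w_A,-3,3),\qquad X_A=Z_A/p_0 .$$
Let $\tau=X_{\mathsf t}$, and let $X^{(n)}$ be the vector of copy $n$. The controller is a circuit that computes
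$$\begin{aligned}
\lambda_n&=\big[\tfrac8h\big(\tau-\tfrac12-\tfrac{nh}4\big)\big],\\
Y^{(n)}&=X^\star+\operatorname{clip}\big(G(X^{(n)})-X^\star,\,-2\lambda_n,\,2\lambda_n\big),\\
\gamma&=\min\{[20\tau-11],\ [1-2x_3/h^2]\},\\
\kappa&=\min\{\gamma,\ \max_n[3X^{(n)}_1-1]\},\\
Y_o&=\operatorname{clip}\big(\operatorname{clip}(KX_o,-1,1)+2\operatorname{clip}(\operatorname{med}_nX^{(n)}_2,-\gamma,\gamma),\,-1,\,1\big).
\end{aligned}$$
Here $K\ge1$ is an absolute constant, chosen in Section 6.3.

Each register $A\ne\mathsf t$ now has a *target* $Y_A\in[-1,1]$. Copy $n$ is reset when $\lambda_n=0$ and advances when $\lambda_n=1$. We call $\kappa$ the *hold*.

The controller reads $\hat w_A$ only through the single gate $(3-\hat w_A)_+$. Its output gates are $(\kappa)_+$ and, for $A\ne\mathsf t$, the gates $(Y_A-Z_A)_+$ and $(Z_A-Y_A)_+$.

**Switches.** The controller must be off when the pair is inactive. We precede it with eight gates $e_{ij}=(400D_i-j)_+$, for $i\le2$ and $j\le4$, and put
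$$E=2-\sum_{i\le2}(e_{i1}-e_{i2}),\qquad E'=2-\sum_{i\le2}(e_{i3}-e_{i4}).$$
For each gate $u$, let $B_u\ge0$ be the upper bound on its argument given by the triangle inequality. We use $0\le D_i\le2$, $0\le x_3\le1$, $\hat w_A\ge-h^{-4}$, and the ranges $[0,B_{u'}]$ of earlier gates $u'$. Subtract $(B_u+1)E'$ from the argument of each output gate. Subtract $(B_u+1)E$ from the argument of every other gate of the controller.

**Gates as units.** Each gate becomes a unit of rate $h^3$. Its form is the argument of the gate, with values of units in place of the $D_i$ and of earlier gates. The gate reading register $A$ has $A$ as its mover, and the term $-\hat w_A$ is omitted from its form. Output gates have scale $h^4$, and the other gates have scale $h^3/(B_u+1)$. We set:

- $R_{Ab}=h^{-4}$ for the meter $b$ of $(Y_A-Z_A)_+$, and $R_{Ab}=-h^{-4}$ for the meter $b$ of $(Z_A-Y_A)_+$;
- $R_{3b}=4h^{-3}$ for the meter $b$ of the hold;
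- $R_{\mathsf t1}=R_{\mathsf t2}=1$.

**The filler.** One last unit has the special form
$$q_a=p_{-a}(x)-p_0-E(x),\qquad q_b=x_a/h^3-1 .$$
It keeps the probability of continuing constant while the program runs.

Players other than clock players and registers are *neutral*. Their rows of $R$ are zero. Let $r_i(\emptyset)$ be $-2$ for clock players, $-h^{-4}$ for registers, and $0$ for neutral players. Then never quitting guarantees player $i$ at least $r_i(\emptyset)$. Additional neutral players with $q_i=-1$ can be added freely, since they are silent in all profiles analysed below.

Theorem 4(c) follows from the construction. In particular, the rewards of $o$ involve only $h$.

### 4.3 One Stage

Let $U=(W/h)^{O(1)}$ bound $1/h$ and all rewards and coefficients. A profile $x$ is *$\delta$-supported at $w$* if $x_i>0$ implies $g_i\ge-\delta$, and $x_i<1$ implies $g_i\le\delta$. A quantity is *negligible* if its size is at most $U^{O(1)}\delta$. We write $\approx$ for equality up to a negligible quantity.

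The *duration* of a stage is $\Delta=x_1+x_2+x_3+x_4$. A stage is *clean* if $D_1,D_2\ge0.01$, $x_3\le h^2/2$ and $x_4=0$.

**Lemma 5.** *Let $w\ge r(\emptyset)$ and $\|w\|\le U$. Let $x$ be $\delta$-supported at $w$, where $0\le\delta\le U^{-C}$ for a large constant $C$.*

*(a) Fix a player $j$. If $\hat w_i\le\delta$ for all neutral $i\ne j$, then $x_j\le1/2$. If $j$ is neutral, then also $x_j\le\sum_{i\ne j}x_i$.*

*Now suppose that $\hat w_i\le\delta$ for all neutral $i$.*

*(b) A clock player has $x_i\le h(1+2\delta)$. He is silent if $\hat w_i>\delta$, and he fires at* full rate*, meaning $x_i\approx h$, if $\hat w_i<-\delta$. All other players together have quitting probability $O(h\Delta)$. The gates and the filler are silent unless $\Delta\ge h/2$.*

*(c) Let $\tilde\kappa$ be the value of the hold unit. For clock players $i$ and registers $A\ne\mathsf t$,*
$$f_i=pw_i+\sum_{j\le4}R_{ij}x_j+4h\tilde\kappa\,\mathbf 1_{i=3}+O(\delta x_i),$$
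$$f_A\approx\hat w_A+\mu_A(Y_A-Z_A),\qquad \tilde\kappa\approx\mu\kappa .$$
*The factors $\mu,\mu_A$ lie in $[0,1]$. They are $1$ if $\min(D_1,D_2)\ge0.01$, and $0$ if $\min(D_1,D_2)\le0.0075$.*

*(d) In a clean stage, $p_{-A}\approx p_0$ for every register with $w_A\le2$.*

The proof is in Appendix B. We say that the hold is *on* if $\mu\kappa>0$.

We will read sequences of stages backward in time and call them *steps*. A step turns $w$ into $w'$, and primes always denote quantities after the step. Define *shares* $m_1,\dots,m_4$ and a quantity $J\ge0$ by
$$m_j'=pm_j+x_j,\qquad J'=pJ+4h\tilde\kappa,\qquad M=m_1+m_2 .$$
By Lemma 5(b), $1-p=(1+O(h))\Delta$. By Lemma 5(c), the update $w'=f$ preserves the relations
$$\begin{gathered}
w_1\approx200m_3-m_4-m_2,\qquad w_2\approx200m_3-m_4-m_1,\\
w_3\approx200m_4-M+J,\qquad w_4\approx200M-m_3,\\
M+m_3+m_4=1+O(h).
\end{gathered}\tag{1}$$
A clock player fires only when $\hat w_i\le\delta$. So (1) implies:

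> **(F)** The pair fires only if $m_3\le0.01$. Player 3 fires only if $m_4\le0.01$. Player 4 fires only if $M\le0.01$.

In particular, the three groups never fire in the same step.

## 5 On the Existence of Equilibria

*Proof of Theorem 4(a).* Start with $(w_1,\dots,w_4)=(-1,-1,200,0)$ and all other coordinates zero. Take $m_4=1$, and let $J$ and the other shares be zero. Repeatedly choose a Nash equilibrium of the one-stage game at $w$, and let $w'$ be its payoff.

Lemma 5 applies with $\delta=0$. Everyone continues with positive probability, so $w'=f$. Neutral coordinates stay zero, $w\ge r(\emptyset)$ persists, and (1) and (F) hold throughout.

We claim that some clock player always has $w_i<0$. Such a player fires at rate $h$.

- If his successor group is silent, then $w_i'<0$. For $i=3$ we use here that $x_3=h$ turns the hold off.
- Otherwise a member $j$ of the successor group fires, so $w_j\le0$, and the third group is silent. Then $w_j'<0$, unless $j=3$ and the hold is on. In that case $x_1=x_2=h$ and $x_3<h^2/2$, so $w_1'\le-h+100h^2<0$.

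Thus $p\le1-h$ in every step. We have arbitrarily long backward sequences in a compact set. A diagonal argument gives a forward sequence $(x(t),w(t))_{t\ge0}$ in which $x(t)$ is an equilibrium at $w(t+1)$, with payoff $w(t)$ and with $p(t)\le1-h$. Hence $w(t)$ is the payoff of $x$ from stage $t$ on.

Under any deviation by player $i$, consider the process that equals $w_i(t)$ before absorption and equals his absorbing reward afterward. It is a supermartingale. It dominates his stage reward, because $w_i\ge r_i(\emptyset)$. So his expected reward at every stage is at most $w_i(0)$. The same holds in every subgame, which proves that the equilibrium is exact, subgame perfect and uniform. ∎

## 6 Every Equilibrium Runs the Program

### 6.1 The Approximation Guarantee

An $\varepsilon$-equilibrium may contain mistakes, threats and arbitrarily many nearly inactive stages. The next lemma removes these difficulties. Its proof is in Appendix C.

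**Lemma 6.** *Let $\delta>0$ be as in Lemma 5, let $H\ge1$, and let $\varepsilon\le(\delta e^{-H})^{C}$ for a large constant $C$. For every $\varepsilon$-equilibrium $x$ there are profiles $y(0),\dots,y(N-1)$ and vectors $w(0),\dots,w(N)\ge r(\emptyset)$ of norm at most $U$ such that:*

1. *$\|w(0)-v(x)\|\le\varepsilon$;*
2. *$y(t)$ is $\delta$-supported at $w(t+1)$, and $\hat w_i\le\delta$ there for all neutral $i$;*
3. *$\sum_t\|w(t)-f(y(t),w(t+1))\|\le\delta$;*
4. *$\sum_t\|y(t)\|_1\ge H$.*

Suppose that the program answers $\sigma$ within $(T,\nu)$. Take $\delta=(\nu h/W)^{C_1}$, with $C_1$ so large that negligible quantities are below $\nu h^{10}$. Take $H=C_2(hT+\log(1/\delta))$ with $C_2$ large. The condition on $\varepsilon$ then has the form stated in Theorem 4(b).

We read the sequence of Lemma 6 backward, from $w(N)$ to $w(0)$, and write $x$ for the profile in the current step. The total duration is at least $H/2$. The shares and $J$ start at zero.

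**Lemma 7.** *After an initial period of duration $O(\log(1/\delta))$, the relations (1) hold. Moreover $J=O(1)$, $w_{\mathsf t}=M+O(h)$, and $|w_A|\le2$ for all registers.*

*Proof.* In each step, the discrepancy in a formula for $w_i$ in (1) is multiplied by $p$. It then changes by $O(\delta\Delta)$ and by errors whose total is at most $\delta$. Since $1-p=(1+O(h))\Delta$, the initial discrepancy dies out and the rest is negligible. The same recursion gives the sum of the shares and the bound on $J$. It also gives the timer estimate, since $p_{-\mathsf t}=p+O(h\Delta)$.

For $A\ne\mathsf t$, adding $\mu_A(Y_A-Z_A)$ moves $\hat w_A$ toward $Y_A\in[-1,1]$ without overshooting. So each step multiplies the distance from $w_A$ to $[-1,1]$ by at most $p_{-A}$. The additional errors are the summable ones, and negligible ones that occur only when $\Delta\ge h/2$. ∎

We discard the initial period. By Lemma 5(c,d), every clean step now satisfies
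$$X_A\approx w_A,\qquad w_A'\approx Y_A\quad(A\ne\mathsf t),\qquad w_{\mathsf t}'\approx p_0w_{\mathsf t}+2h.\tag{2}$$

### 6.2 The Clock

*Soon* means within a duration bounded by an absolute constant. We use three simple facts.

- A clock player with $w_i\le-h^2$ fires at full rate.
- If a clock player stays silent, his share soon falls below any given positive constant.
- If he keeps firing at full rate, his share soon exceeds $1/5$, because $\Delta\le4h(1+2\delta)$.

A *launch* is a step with $M\le0.01<M'$. A *break* is a step in which $M>0.01$, both members of the pair fire at full rate, and $x_3>h^2/2$.

**Lemma 8.** *If $M\le0.01$, a launch occurs soon.*

*Proof.* Suppose that $M$ stays at most $0.01$.

While $m_3>0.01$, the pair is silent. Then $M$ soon becomes so small that $w_4<-0.005$. Player 4 fires at full rate, so $m_4$ grows and silences player 3. Hence $m_3\le0.01$ soon.

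From then on $m_4>0.9$, and player 3 stays silent. Soon $w_1<-1/2$, so player 1 fires at full rate. This soon makes $M>1/5$, a contradiction. ∎

**Lemma 9.** *After a break, $M\le0.01$ soon. Until then $x_3>h^2/2$, and hence $\gamma=0$.*

*Proof.* While $M>0.01$, player 4 is silent. At the break, $\hat w_3\le\delta$ and the hold is off, so $w_3'\le-h$. As long as the hold stays off, $w_3'\approx pw_3-x_1-x_2$.

By induction, $w_3\le-h^2$ for any given constant duration, provided $h_0$ is small and $M$ stays above $0.01$. Indeed, this inequality makes player 3 fire at full rate, which keeps the hold off. So $m_3$ soon exceeds $1/5$. This silences the pair, and $M$ soon falls to $0.01$. ∎

**Lemma 10.** *(a) If $w_1,w_2\le-0.005$ and $M\ge0.3$, a break occurs within duration $O(1+hT)$. Until then $w_1,w_2$ never rise above the larger of their initial value and $-0.4$, and $M$ stays at least $0.3$.*

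*(b) From any step, a launch occurs within duration $O(1+hT)$.*

*Proof.* (a) By induction, before the break the pair fires at full rate, $x_4=0$ and $x_3\le h^2/2$. In these steps, for $i=1,2$,
$$w_i'=(1-2h)w_i-h+O(h^2),\qquad M'=(1-2h)M+2h+O(h^2).$$
This gives the stated bounds. It also shows that soon $w_1,w_2\le-0.4$ and $M\ge0.7$.

All further steps before the break are clean and have $\lambda_n=1$. By (2), each copy follows a $\nu$-orbit. By (P1), all copies are idle after $T$ more steps, and the hold is then off. Now $w_3'\approx pw_3-2h$, starting from $w_3=O(1)$ (in fact from at most an absolute constant). So player 3 soon fires at full rate, which is a break.

(b) By Lemma 8 it suffices to reach $M\le0.01$. Until then player 4 is silent. If the hold is on in some step, the hypotheses of (a) hold there, and we apply (a) and Lemma 9.

If the hold stays off, then $m_4$ and $J$ soon become so small that $w_3<-0.005$. Player 3 fires at full rate, the pair is silenced, and $M$ soon falls to $0.01$. ∎

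### 6.3 One Round

**Lemma 11.** *After a launch, $M$ soon reaches $0.3$. All steps from then until the next break are clean. In each of them*
$$\sigma\operatorname{clip}(\operatorname{med}_nX_2^{(n)},-\gamma,\gamma)\ge-\nu,$$
*and in at least one of them $\sigma Y_o\ge0.98$.*

*Proof.* **The pair reaches full rate.** The pair fires at the launch. So $m_3\le0.01$ there, and by (1) the quantity $\phi=200m_3-m_4$ is at most $0.011$.

After the launch, and as long as $M\le0.9$, rule (F) keeps players 3 and 4 silent. Indeed, $M$ does not decrease, $m_3$ does not increase, and $m_4>0.08$. The bound on $\phi$ persists, and $M$ soon reaches $0.3$.

When $M$ first reaches $0.1$, one of $m_1,m_2$ is at least $0.05$, say $m_2$. Until $M$ reaches $0.3$, the product of the factors $p$ is $7/9+O(h)$, so $m_2\ge0.037$. Thus $w_1\approx\phi-m_2\le-0.025$, and player 1 fires at full rate. He therefore contributes about half or more of the new share of the pair, which gives $m_1\ge0.09$ at the end.

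So $w_1,w_2\le-0.025$ when $M$ reaches $0.3$. By Lemma 10(a), all steps from then until the break are clean.

**Two copies start correctly.** By (2), $\tau$ changes by $2h(1-\tau)+O(h^2)$ in each of these steps. Near $\tau=1/2$ the change is $h+O(h^2)$. The three intervals on which some $\lambda_n$ lies strictly between $0$ and $1$ are disjoint, and they lie in an interval of length $5h/8$. So $\tau$ visits at most one of them.

For at least two copies, therefore, $\lambda_n$ jumps from $0$ to $1$ and stays there until the break. Call two such copies *good*. By (2), each follows a $\nu$-orbit that starts within $\nu$ of $X^\star$.

By (P2), both good copies have $\sigma X_2^{(n)}\ge-\nu$ whenever $\gamma>0$. The median lies between their two values, which proves the displayed inequality.

**The clock waits for the answer.** At the first step with $\tau\ge0.6$, relation (1) gives $w_3\ge h$. In any step with $w_3\ge h$ and $\tau\ge0.6$, player 3 is silent and $\gamma=1$. If a good copy is busy in that step, then $\kappa=1$, so
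$$w_3'\approx pw_3-2h+4h,\qquad\text{and hence}\qquad w_3'\ge h .$$
By (P1) we thus reach, before the break, a step with $\gamma=1$ in which neither good copy is busy. By (P2), the median is then within $\nu$ of $\sigma$. Hence $\sigma Y_o\ge1-2\nu\ge0.98$. ∎

*Proof of Theorem 4(b).* By Lemmas 10 and 11 and the choice of $H$, the sequence contains a launch followed by a clean step with $\sigma w_o'\ge0.9$. We show that the sign of $w_o$ is never lost afterward.

By Lemmas 8, 9 and 11, the period from a break until $M$ reaches $0.3$ after the next launch has duration at most an absolute constant $C_0$. Put $c_1=0.8e^{-2C_0}$ and $K=2/c_1$. This is not circular, because $C_0$ does not depend on $K$.

In a clean step covered by Lemma 11, the inequality $\sigma w_o\ge c_1$ gives $\sigma Y_o\ge1-2\nu$. Hence $\sigma w_o'\ge0.9$.

In the period after a break we have $\gamma=0$, first by Lemma 9 and then because $\tau<0.55$. So $Y_o=\operatorname{clip}(KX_o,-1,1)$, and $\sigma w_o'\ge\min(\sigma\hat w_o,1)$ up to negligible errors. The product of the factors $p_{-o}$ over this period is at least $e^{-2C_0}$. Thus $\sigma w_o\ge c_1$ throughout the period.

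By induction over the rounds, $\sigma w_o(0)\ge c_1$. Therefore $\sigma v_o(x)\ge c_1-\varepsilon\ge c_1/2=:c_0$. ∎

## 7 Constructing the Programs

### 7.1 From Stack Machines to Programs

A *stack machine* has a finite control and a fixed number of stacks. A rule requires a control state and a word, possibly empty, on top of each stack. It replaces these words and changes the state. Two rules for the same state require different top symbols on some stack. There are two halting states, labelled $\pm1$. The machine also stops if no rule applies.

We use the standard encoding of stacks by real numbers [24, 26]. Number the symbols and states from $1$ to $q$, and let $b=2q+2$. For a word $u$ put
$$\langle u\rangle(y)=\sum_{j=1}^{|u|}2u_jb^{-j}+b^{-|u|}y .$$
The intervals $\langle a\rangle[0,1]$ for distinct symbols $a$ are at distance at least $1/b$. So every $y\in[0,1]$ decodes to a unique maximal word, finite or infinite. That word begins with $u$ exactly when $y\in\langle u\rangle[0,1]$. Codes of infinite words lie in $[2/b,1-1/b]$.

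Replacing $u$ by $u'$ is the affine map $\langle u'\rangle\circ\langle u\rangle^{-1}$ on $\langle u\rangle[0,1]$. One more coordinate stores the control state $a$, in the interval $\langle a\rangle[0,1]$. A rule sends it to $\langle a'\rangle(1/2)$, where $a'$ is the new state.

Each rule thus becomes an affine map $\Phi$ on a closed *working box*. Each halting state becomes a *halting box*. These boxes are at mutual distance at least $1/b$. The *core* of a box is obtained by replacing each factor $\langle u\rangle[0,1]$ with $\langle u\rangle[\frac1{2b},1-\frac1{2b}]$. Let $z^\star$ encode the initial configuration, with each stack extended by an infinite constant word. This point is rational.

**Lemma 12.** *Suppose that $0<\nu\le0.01$ and that:*

- ***(Q1)** no $\nu$-orbit of $\Phi$ has $T$ consecutive points in working boxes;*
- ***(Q2)** every $\nu$-orbit starting within $\nu$ of $z^\star$ stays in cores of working boxes until it enters the core of the halting box $\sigma$.*

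*Then the program below answers $\sigma$ within $(T,\nu)$. Its number of gates depends only on the numbers of rules and stacks.*

*Proof.* For a working box $B$ with map $\Phi_B$, let $\mu_B(z)=[1-b\operatorname{dist}(z,B)]$. Define
$$\tilde\Phi=\operatorname{clip}\Big(\sum_B\operatorname{clip}(\Phi_B,-\mu_B,\mu_B),\,-1,\,1\Big).$$
This circuit agrees with $\Phi$ on the working boxes.

Let $\psi$ be a $[0,1]$-valued circuit that equals $1$ on the cores of the working boxes and $0$ outside those boxes. It can be built as a maximum of minima of clipped affine functions. Define $\psi_+$ and $\psi_-$ in the same way for the two halting boxes.

On points $(X_1,X_2,z)$, put $\beta=[3X_1-1]$ and
$$\begin{aligned}
G_1&=\min(\beta,\psi),\\
G_2&=\operatorname{clip}\big([3X_2-1]-[-3X_2-1]+\min(\beta,\psi_+)-\min(\beta,\psi_-),\,-1,\,1\big),\\
G_z&=\tilde\Phi(z).
\end{aligned}$$
The starting point is $X^\star=(1,0,z^\star)$.

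If a point of a $\nu$-orbit is not idle, then its predecessor is not idle and has $z$ in a working box. So (Q1) gives (P1).

Under (Q2), the orbit stays within $\nu$ of $(X_1,X_2)=(1,0)$ up to and including the time when $z$ enters the halting core. Afterward it stays within $\nu$ of $(0,\sigma)$. This is (P2). ∎

### 7.2 PSPACE-Hardness

*Proof of Theorem 1(b).* Fix a two-stack machine that decides the truth of quantified Boolean formulas. On inputs of length $n$ it uses stack height $O(n)$ and at most $T_0=2^{O(n)}$ steps.

Add a countdown coordinate with range $[0,1]$. It starts at $1/2$ and decreases by $1/(4T_0)$ in each step. For $\nu\le1/(8T_0)$, condition (Q1) holds with $T=10T_0$.

An error in a stack coordinate is multiplied by $b$ at each pop and divided by $b$ at each push. Along the true run, the total error is therefore at most $(T_0+1)\nu b^{O(n)}$. So (Q2) holds for some $\nu=2^{-O(n)}$.

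Apply Lemma 12 and Theorem 4 with $h=\min(h_0,1/T)$. The rewards have size $2^{O(n)}$, and the sign of $v_o$ gives the answer in every $\varepsilon$-equilibrium for some $\varepsilon=2^{-O(n)}$. After rescaling the rewards into $[0,1]$, a solution of Approximate Equilibrium with a suitable $L=2^{O(n)}$ decides the formula. Membership is Lemma 2. ∎

### 7.3 Uncomputability

Fix a two-stack machine $\mathcal U$ whose accepted inputs and rejected inputs form recursively inseparable sets. We may assume that it never gets stuck and never removes its bottom markers.

For an input $\omega$ we build a machine $\mathcal M_\omega$. It has the two work stacks of $\mathcal U$, two token stacks, and a log stack. It uses four operations.

- **load** saves the simulated control state on the log. It then places the initial configuration of $\mathcal U$ on input $\omega$, with bottom markers, on top of the work stacks.
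- **unload** is the inverse of load.
- **step** performs one step of $\mathcal U$ and logs the rule used. If $\mathcal U$ halts, then $\mathcal M_\omega$ halts with the same answer.
- **undo** pops a rule from the log and reverses it.

The machine runs the following recursive procedure. It applies Hooper's method [25], with a recursion pattern like that of [27].

```
P(A, B):
    push # on B;  load
    while top(A) is a token:  pop A;  P(B, A);  push a token on B;  step
    while top(B) is a token:  pop B;  undo;  P(B, A);  push a token on A
    pop # from B;  unload;  return
```

Return addresses are kept on the log. The finite control records which token stack plays the role of `A`, and this flips at every call and return. An unexpected symbol stops the machine. The initial configuration calls `P` with infinitely many tokens on `A`. Only the words used by load and unload depend on $\omega$, so the number of rules is fixed.

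**Lemma 13.** *Suppose that $\mathcal U$ halts on $\omega$ with answer $\sigma$. Then $\mathcal M_\omega$ halts with answer $\sigma$ from its initial configuration. Moreover, it has no infinite run from any configuration, with finite or infinite stacks.*

*Proof.* Let $\mathcal U$ halt at step $T_0$. The *argument* of a call is the number of tokens on top of its stack `A`.

A call with finite argument $n$ makes nested calls only with arguments below $n$. By induction, a call with argument below $T_0$ returns with all stacks restored, unless it meets an unexpected symbol. A call with argument at least $T_0$ makes nested calls with arguments $0,\dots,T_0-1$ and then halts with answer $\sigma$. This proves the first claim.

Suppose that some run is infinite. Then every call begun during the run has argument below $T_0$ and returns. Call the other invocations *old*. They are the one in progress at the start and those entered by returning from an old invocation.

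In the first loop of an old invocation, the arguments of the nested calls increase. In the second loop they decrease. All are below $T_0$, so both loops end and the invocation returns. Hence there are infinitely many old invocations.

Let $n_r$ be the number of tokens on top of the stack `A` of the $r$-th old invocation when it returns. The next one resumes just after a nested call, with these $n_r$ tokens on its stack `B`. If $n_r>T_0$, its next call has argument at least $T_0$, which is impossible.

Otherwise, in either loop it pushes one more token. Before returning, it moves all tokens on top of `B` to `A`. Hence $n_{r+1}\ge n_r+1$. This contradicts $n_r\le T_0$ for all $r$. ∎

*Proof of Theorem 1(a).* Apply the construction of Lemma 12 to $\mathcal M_\omega$, and then Theorem 4 with a fixed $h\le h_0$. This gives a game $\Gamma_\omega$ with a fixed number of players. It is computable from $\omega$, and it has an exact equilibrium whether or not $\mathcal U$ halts.

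Suppose that $\mathcal U$ halts with answer $\sigma$. An infinite orbit of $\Phi$ in the working boxes would decode to an infinite run of $\mathcal M_\omega$. By Lemma 13 there is none.

The union of the working boxes is compact, and $\Phi$ is continuous on it. If it contained a $(1/T)$-orbit of length $T$ for every $T$, a diagonal limit would give an infinite orbit. So (Q1) holds for some $T$ and all small $\nu$. The true run is finite and stays in the interiors of the cores, so (Q2) also holds for small $\nu$.

By Theorem 4(b), every equilibrium payoff $v$ of $\Gamma_\omega$ satisfies $\sigma v_o\ge c_0$.

Now rescale each player's rewards into $[0,1]$ separately. By Theorem 4(c), the rescaling of $o$ can be chosen independently of $\omega$, with $0$ sent to $1/2$. So there is a constant $\alpha>0$ such that $\sigma(v_o-1/2)\ge2\alpha$ whenever $\mathcal U$ halts with answer $\sigma$.

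An algorithm for $\alpha$-Equilibrium Payoff would halt on every $\Gamma_\omega$. Comparing its output for $o$ with $1/2$ would separate the accepted inputs of $\mathcal U$ from the rejected ones, which is impossible. ∎

## 8 Conclusion

The **PPAD** upper bound for general-sum stochastic games depends on discounting. Without discounting, games of a fixed size can force every equilibrium to carry out an arbitrary computation. So no general planning or learning algorithm can be guaranteed to stop near an equilibrium payoff, even with full knowledge of the game.

Our number of players is large, and we have not tried to minimize it. We do not know the least number for which Theorem 1 holds. The upper bound in Lemma 2 is only for quitting games. Our results also leave open whether every quitting game has an equilibrium payoff.

## References

1. L. S. Shapley. Stochastic games. *PNAS* 39, 1953.
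2. A. M. Fink. Equilibrium in a stochastic $n$-person game. *J. Sci. Hiroshima Univ.* 28, 1964.
3. X. Deng, N. Li, D. Mguni, J. Wang, Y. Yang. On the complexity of computing Markov perfect equilibrium in general-sum stochastic games. arXiv, 2021.
4. C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM J. Comput.* 39, 2009.
5. X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *J. ACM* 56, 2009.
6. C. Daskalakis, N. Golowich, K. Zhang. The complexity of Markov equilibrium in stochastic games. *COLT*, 2023.
7. Y. Jin, V. Muthukumar, A. Sidford. The complexity of infinite-horizon general-sum stochastic games. *ITCS*, 2023.
8. A. Filos-Ratsikas, K. A. Hansen, K. Høgh, A. Hollender. FIXP-membership via convex optimization: games, cakes, and markets. *FOCS*, 2021.
9. R. Brafman, M. Tennenholtz. R-MAX: a general polynomial time algorithm for near-optimal reinforcement learning. *JMLR* 3, 2002.
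10. J.-F. Mertens, A. Neyman. Stochastic games. *Int. J. Game Theory* 10, 1981.
11. K. A. Hansen, M. Koucký, N. Lauritzen, P. B. Miltersen, E. Tsigaridas. Exact algorithms for solving stochastic games. *STOC*, 2011.
12. N. Vieille. Two-player stochastic games I, II. *Israel J. Math.* 119, 2000.
13. E. Solan. Three-player absorbing games. *Math. Oper. Res.* 24, 1999.
14. A. Neyman. Lim-average equilibrium in stochastic games. arXiv:2612.15000, 2026.
15. J. Flesch, F. Thuijsman, K. Vrieze. Cyclic Markov equilibria in stochastic games. *Int. J. Game Theory* 26, 1997.
16. E. Solan, N. Vieille. Quitting games. *Math. Oper. Res.* 26, 2001.
17. R. S. Simon. The structure of non-zero-sum stochastic games. *Adv. Appl. Math.* 38, 2007.
18. G. Ashkenazi-Golan, I. Krasikov, C. Rainer, E. Solan. Algorithms for computing equilibrium payoffs in quitting games. Manuscript, 2022.
19. S. Bose, R. Ibsen-Jensen, P. Totzke. Bounded-memory strategies in partial-information games. arXiv:2405.09406.
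20. M. Ummels, D. Wojtczak. The complexity of Nash equilibria in limit-average games. arXiv:1109.6220, 2011.
21. P. Bouyer, N. Markey, D. Stan. Mixed Nash equilibria in concurrent terminal-reward games. *FSTTCS*, 2014.
22. L. Brice, T. A. Henzinger, K. S. Thejaswini. Algorithms for equilibria in concurrent stopping games. arXiv:2607.24219, 2026.
23. P. Goldberg, C. Papadimitriou, R. Savani. The complexity of the homotopy method, equilibrium selection, and Lemke–Howson solutions. *ACM Trans. Econ. Comput.* 1, 2013.
24. H. Siegelmann, E. Sontag. On the computational power of neural nets. *JCSS* 50, 1995.
25. P. K. Hooper. The undecidability of the Turing machine immortality problem. *J. Symb. Logic* 31, 1966.
26. V. Blondel, O. Bournez, P. Koiran, J. Tsitsiklis. The stability of saturated linear dynamical systems is undecidable. *JCSS* 62, 2001.
27. J. Cassaigne, N. Ollinger, R. Torres-Avilés. A small minimal aperiodic reversible Turing machine. *JCSS* 84, 2017.

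## Appendix A: Detailed Proofs from Section 3

### A.1 Proof of Lemma 2

Let $\varepsilon=1/L$, and round the rewards to multiples of $\varepsilon/16$. By the promise, the rounded game has an $\varepsilon/4$-equilibrium. It suffices to find the payoff of an $\varepsilon/2$-equilibrium of the rounded game.

A strategy is a distribution of a quitting date in $\mathbb N\cup\{\infty\}$. Put $m=16kL$, and replace each distribution function $F_j$ by $\lfloor mF_j\rfloor/m$. When the other dates are fixed, any payoff is a step function of the date of $j$, with at most two jumps. So each replacement changes every payoff, including the payoff of every deviation, by at most $2/m$. We obtain an $\varepsilon/2$-equilibrium in which each strategy is uniform on a multiset of $m$ dates, called *atoms*.

We search for such a profile backward in time. At a date $t$ we record three numbers for each player $i$:

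- the number $n_i$ of his atoms that are at least $t$;
- the sum $V_i$ of his payoffs over all $k$-tuples of such atoms;
- the maximum $V_i^*$, over his own dates from $t$ on, of the corresponding sum over the other players' atoms.

After the last finite atom, these values are $V_i=r_i(\emptyset)\prod_jn_j$ and $V_i^*=\max(r_i(\emptyset),r_i(\{i\}))\prod_{j\ne i}n_j$.

Suppose that each player $j$ places $a_j\ge0$ atoms at the preceding date. For $S\subseteq I\setminus\{i\}$ put $\pi_S=\prod_{j\in S}a_j\prod_{j\notin S\cup\{i\}}n_j$. The new values are $n_i+a_i$,
$$V_i+\sum_{S\ne\emptyset}r_i(S)\prod_{j\in S}a_j\prod_{j\notin S}n_j,$$
and
$$\max\Big\{V_i^*+\sum_{\emptyset\ne S\subseteq I\setminus\{i\}}r_i(S)\pi_S,\ \sum_{S\subseteq I\setminus\{i\}}r_i(S\cup\{i\})\pi_S\Big\}.$$
Accept a record if $n_i=m$ and $V_i^*/m^{k-1}\le V_i/m^k+\varepsilon/2$ for all $i$, and output $V/m^k$.

This is a reachability problem in a graph with $(kL)^{O(k^2)}$ vertices, each described by polynomially many bits. Graph search gives the time bound. Savitch's theorem gives the space bound. ∎

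### A.2 Proof of Corollary 3

Take the games of Section 7 before the final rescaling, and divide the rewards of $o$ so that they lie in $[-1,1]$. When the answer is $\sigma$, there are $c,\varepsilon_0\in(0,1)$ such that $\sigma v_o\ge c$ in every $\varepsilon_0$-equilibrium. In Section 7.2 both are $2^{-O(n)}$.

Add an initial state at which only $o$ and a new player $o'$ have a choice. If both continue, the quitting game begins, and $o'$ has one action and reward $0$ there. Otherwise the game is absorbed. The rewards of $(o,o')$ are then $(0,0)$ if only $o$ quits, $(0,-1)$ if only $o'$ quits, and $(-1,1)$ if both quit. The other players get $0$. An exact equilibrium exists by Theorem 4(a) and Nash's theorem.

Consider an $\varepsilon$-equilibrium with $\varepsilon\le\min(c,\varepsilon_0)/200$. Let $x$ and $y$ be the initial quitting probabilities of $o$ and $o'$, and let $V$ be the continuation payoff of $o$. Their gains from quitting are $-y-(1-y)V$ and $2x-1$.

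If $x\ge0.6$, then $y\ge1-5\varepsilon$, which forces $x\le2\varepsilon$. If $y\ge0.9$, then $x\le2\varepsilon$, which forces $y\le2\varepsilon$. So the quitting game is reached with probability at least $0.04$. The continuation is thus a $25\varepsilon$-equilibrium, and $\sigma V\ge c$.

If $\sigma=1$, the gain of $o$ is at most $-c$, so $x\le0.01$. If $\sigma=-1$ and $x\le0.4$, then $y\le5\varepsilon$. The gain of $o$ is then at least $c/2$, which forces $x\ge0.98$, a contradiction. So $x>0.4$ when $\sigma=-1$. Knowing $x$ within $0.1$ therefore determines $\sigma$. ∎

## Appendix B: Detailed Proofs from Section 4

*Proof of Lemma 5.* **One unit.** Consider a unit other than the filler. Let $\xi$ be its value and let $\zeta=\ell(x)-\hat w_a$. Then $g_a=\zeta-\xi$ and $g_b=x_a/c-1-\hat w_b$, with $\hat w_b\ge0$.

- **(U1)** If $x_b>0$, then $x_a\ge c(1-\delta)$. If $x_a>0$, then $\xi\le\zeta+\delta$. Hence $\xi\le(\zeta+\delta)_+$, and both players are silent when $\zeta<-\delta$.
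- **(U2)** If $\hat w_b\le\delta$ and $\eta\zeta\le1/2$, then $x_a\le c(1+2\delta)$ and $\xi\ge\zeta-\delta$.

(U1) is immediate from the definition of $\delta$-supported. For (U2), a larger $x_a$ would force $x_b=1$, and this would force $x_a=0$. So $x_a<1$, and therefore $g_a\le\delta$.

**The ideal circuit.** Evaluate the switches and the modified controller exactly, and let $D=\min(D_1,D_2)$. Then $E,E'\ge0$, and:

- $E\ge1$ if $D\le1/400$, and $E=0$ if $D\ge2/400$;
- $E'\ge1$ if $D\le3/400$, and $E'=0$ if $D\ge4/400$.

Every gate stays in $[0,B_u]$. An output gate has argument at most $-1$ unless $E'<1$, and in that case $E=0$. So each output equals its unmodified value, which is at most $4$, times a factor as described in (c).

**Induction over the units.** Go through the units in order. Suppose that all earlier neutral players have $\hat w_i\le\delta$. By (U1) and (U2), the earlier values are within a negligible distance of the ideal ones, since the circuit has constant size and coefficients at most $U$. Hence $\eta\zeta\le h^3$ in the current unit.

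By (U1), its meter has $x_b\le2h^3$, whatever $\hat w_b$ is. If $\hat w_b\le\delta$, its mover has $x_a\le c(1+2\delta)$ by (U2).

A clock meter fires only if its own mover has probability at least $h/2$. If $x_1,x_2<h/2$, the units of players 1 and 2 therefore have value exactly zero. All switch gates are then silent, so $E=E'=2$, and all other gates are silent as well.

**The filler.** If $x_a>0$, then $p_{-a}-p_0-E\ge-\delta$, so $E<1/2$. Thus $D>1/400$ and $x_1,x_2\approx h$. The same inequality now gives $x_b\le2h^2$. As before, $x_b>0$ requires $x_a\ge h^3(1-\delta)$.

If $\hat w_b\le\delta$, then $x_a\le h^3(1+2\delta)$. Otherwise we would have $x_b=1$, hence $p_{-a}=0$, and so $x_a=0$.

Applying these bounds to the unit of $j$ proves (a). Applying them to all units proves (b).

**Part (c).** The statements about $f_A$ and $\tilde\kappa$ follow from the output values and the choice of $R$. For a clock player whose unit has value $\xi$,
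$$f_i-pw_i-\sum_{j\le4}R_{ij}x_j-4h\tilde\kappa\,\mathbf 1_{i=3}=x_i\hat w_i+h\xi .$$
If $x_i=0$, the right side is zero. If $\hat w_i<-\delta$, then $x_i=h(1+O(\delta))$ and $\xi=-\hat w_i+O(\delta)$, with $\hat w_i\ge-2$. If $|\hat w_i|\le\delta$, then $\xi\le2\delta$, and $\xi>0$ requires $x_i\ge h/2$. In each case the right side is $O(\delta x_i)$.

**Part (d).** In a clean stage $E\approx0$. If the filler's meter were silent, we would have
$$p_{-a}\ge(1-h)^2\big(1-h^2/2-O(h^3)\big)>p_0+h^2/4 .$$
This would force $x_a=1$. So the meter fires, $x_a\approx h^3$ and $g_a\approx0$. Hence $p_{-a}\approx p_0$.

The gate reading a register $A$ with $w_A\le2$ has positive value, so $x_A\approx h^3$. Therefore $p_{-A}=p_{-a}(1-x_a)/(1-x_A)\approx p_0$. ∎

## Appendix C: Detailed Proofs from Section 6

*Proof of Lemma 6.* Let $w_i(t)$ be the supremum of the payoffs of player $i$ against $x_{-i}$ from stage $t$ on. Let $v_i(t)\le w_i(t)$ be his actual payoff from that stage. Then $w(t)\ge r(\emptyset)$, and item 1 holds.

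With $f(t)$ and $g(t)$ evaluated at $(x(t),w(t+1))$, we have $w_i(t)=f_i(t)+g_i(t)_+$. Put $\rho_i=x_i(-g_i)_++(1-x_i)(g_i)_+$. Then
$$w_i(t)-v_i(t)=\rho_i(t)+p(t)\big(w_i(t+1)-v_i(t+1)\big).\tag{3}$$
Let $\Lambda=\log(2U/\delta)$ and $\theta=e^{-2H-8\Lambda}$. By taking $C$ large, we may assume that $\varepsilon'=\varepsilon\theta^{-k}$ is below any fixed power of $\delta/U$.

**Someone eventually quits.** Suppose that $\prod_t(1-x_j(t))\ge\theta$ for all $j$. Then every stage is reached with probability at least $\theta^k$, and the conditional probability of absorption after stage $t$ tends to zero. So $v_1(t)\to-2$, while the payoff of player 1 from quitting at stage $t$ tends to $0$. He could gain at least $\theta^k>\varepsilon$, a contradiction.

Let $T_1$ be the first stage at which some player $j$ has $\prod_{t\le T_1}(1-x_j(t))<\theta$, and fix this $j$. Each stage $t\le T_1$ is reached with probability at least $\theta^k$. So (3) gives $\sum_{t\le T_1}\rho_i(t)\le\varepsilon'$ for every $i$.

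**Removing mistakes.** For $t\le T_1$, let $y_i(t)$ be $0$ if $g_i(t)<-\delta/2$, be $1$ if $g_i(t)>\delta/2$, and be $x_i(t)$ otherwise. Then
$$\sum_{t\le T_1}|y_i(t)-x_i(t)|\le2\varepsilon'/\delta .$$
The gains are $O(U)$-Lipschitz in the profile. So $y(t)$ is $\delta$-supported at $w(t+1)$.

No player has $y_i(t)>1-\delta/U$. Otherwise all other players would have $|\hat w|\le\delta$ in that stage, and Lemma 5(a) would give $y_i(t)\le1/2$. Hence $1-x_i(t)\ge\delta/(2U)$, and so $g_i(t)_+\le2U\rho_i(t)/\delta$. It follows that
$$\sum_{t\le T_1}\|w(t)-f(y(t),w(t+1))\|\le\delta/2 .\tag{4}$$

**Neutral players.** From now on $p_{-i}$ refers to $y$. For a neutral player, $f_i=\hat w_i$. So (4) gives
$$w_i(t+1)\le\delta/2+U\prod_{t<s\le T_1}p_{-i}(s).\tag{5}$$
Let $z(t)=-\log(1-y_j(t))$. Then $z(t)\le\Lambda$ and $\sum_{t\le T_1}z(t)\ge2H+8\Lambda-1$.

Let $T_2$ be the last stage with $\sum_{T_2\le t\le T_1}z(t)\ge\Lambda$. This sum is at most $2\Lambda$. By (5), every neutral $i\ne j$ has $w_i(t+1)\le\delta$ for all $t<T_2$. Lemma 5(a) then gives $y_j(t)\le1/2$ in these stages. Hence $y_j(t)\ge z(t)/2$, and
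$$\sum_{t<T_2}y_j(t)\ge H+2\Lambda .$$

Let $N$ be the last stage with $\sum_{N\le t<T_2}y_j(t)\ge\Lambda$. Then $\sum_{t<N}y_j(t)\ge H$, which is item 4.

If $j$ is neutral, Lemma 5(a) also gives $p_{-j}(t)\le e^{-y_j(t)}$ for $t<T_2$. By (5), $w_j(t+1)\le\delta$ for $t<N$. This completes item 2, and (4) is item 3. ∎
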